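\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Unirational surfaces and inseparable parametrizations]{Simply connected unirational surfaces and purely inseparable parametrizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider parametrizations $\PP^2\dashrightarrow X$ of smooth projective unirational surfaces over an algebraically closed field of characteristic $p>0$. If $X$ has a purely inseparable parametrization, then it is simply connected. We prove that the converse fails for every $p$: for each power $q$ of $p$ there is a simply connected unirational surface all of whose parametrizations have separable degree divisible by $q+1$. This surface carries no pencil of rational curves, and the divisibility persists for its products with projective spaces. The obstruction is the monodromy of a web to which all moving rational curves are tangent. It also applies to cyclic planes branched along Ballico--Hefez curves. For $q\geq 5$ this gives a surface of degree $q+1$ in $\PP^3$ whose smallest parametrization has degree exactly $2q$.
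\end{abstract}
\maketitle

\section{\bf Introduction}

Throughout, $k$ denotes an algebraically closed field of characteristic $p>0$, and varieties are integral and defined over $k$. We are concerned with the ways in which a unirational surface can be covered by the plane, and in particular with whether the covering can be chosen purely inseparable.

We first fix the terminology. A {\em parametrization} of an $n$-dimensional variety $X$ is a dominant rational map $\PP^n\dashrightarrow X$. The variety is {\em unirational} if it has a parametrization, and {\em purely inseparably unirational} if it has a purely inseparable one. A {\em Zariski surface} is a surface with a purely inseparable parametrization of degree $p$. By the theorem of Castelnuovo and Zariski \cite{Zar58}, a surface with a separable parametrization is rational. A smooth projective surface is {\em supersingular} if its Picard number equals its second Betti number, and {\em simply connected} if its \'etale fundamental group $\pi_1$ is trivial.

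For smooth projective surfaces one has the implications
\begin{equation}\label{chain}
\text{Zariski}\Rightarrow
\begin{array}{c}\text{purely inseparably}\\ \text{unirational}\end{array}
\Rightarrow
\begin{array}{c}\text{unirational,}\\ \pi_1=1\end{array}
\Rightarrow
\begin{array}{c}\text{supersingular,}\\ \pi_1=1,\end{array}
\end{equation}
the last one by \cite{Shi74}. The question of how far this chain can be reversed originates in the work of Shioda \cite{Shi77a}, \cite{Shi77b} (see \cite{KS20} for the case of K3 surfaces). Shioda conjectured that the last arrow is an equivalence, and Church \cite{Chu25} disproved this. Church's surfaces are not unirational, so they do not bear on the middle arrow.

For a unirational variety $X$, write $\sd(X)$ for the least separable degree of a parametrization. Thus $\sd(X)=1$ means that $X$ is purely inseparably unirational. If $X$ is smooth and projective, every parametrization lifts to every finite \'etale cover of $X$ (cf. \cite{Ser59}), and hence
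$$\sd(X)\geq|\pi_1(X)|.$$
For example, the unirational Godeaux surfaces of \cite{Shi77a} have $\sd\geq5$. See also Ito, Ito and Liedtke \cite[Section 8]{IIL20} for surfaces which are covered by rational curves although none of their birational models is fibred in rational curves. As far as we know, no other lower bound for $\sd$ was available for surfaces, and it was open whether the middle arrow of \eqref{chain} can be reversed.

We show that it cannot, in any positive characteristic, and that $\sd$ is unbounded on simply connected surfaces. Let $q$ be a power of $p$, let $a$ be a power of $q$, and put $b=aq$. The group $\mathrm{SL}_2(\FF_q)$ acts through the coordinates $x,y$ on the surface $Y\subset\mathbb A^4$ given by
\begin{equation}\label{eqY}
w^a-w=x^ay-xy^a,\qquad z^b-z=x^by-xy^b .
\end{equation}
Our main result (Theorem \ref{main} and Corollary \ref{cormain}) says that, for large $a$, a smooth projective model $X$ of the quotient is unirational and satisfies
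$$\pi_1(X)=1,\qquad \sd(X\times\PP^n)=q+1\quad\text{for all }n\geq0.$$
More precisely, all parametrizations of $X$ pass through one fixed cover of degree $q+1$, whose monodromy group is $\mathrm{PSL}_2(\FF_q)$. The surface $X$ has no pencil of rational curves, even if singular fibres are allowed. By increasing $a$ one also excludes pencils of any bounded gonality.

The phenomenon already occurs for some known surfaces. Hoang and Shimada \cite{HS15} proved that the cyclic cover of degree $r\mid q+1$ of $\PP^2$, branched along the Ballico--Hefez curve \cite{BH91} of degree $q+1$, is unirational. We prove in Theorem \ref{thmBH} that a smooth projective model $S$ of this cover satisfies
$$\pi_1(S)=1,\qquad \sd(S)=2\qquad\text{whenever } r(q-3)\geq 2(q+1).$$
An example is the sextic
$$w^6=v+2v^3+v^5+u^2v^2+u^4v-u^6$$
in characteristic $5$. For $r=q+1\geq6$ we also find the least degree of a parametrization, which is $2q$ (Corollary \ref{corBH}).

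Section \ref{sec2} develops the obstruction and proves the necessary estimate on the surface \eqref{eqY}. Section \ref{sec3} contains the main theorem and the application to cyclic planes. The idea of using a symmetric differential to force rational curves to be tangent to a web is due to Bogomolov \cite{Bog77}, and Church \cite{Chu25} used it in characteristic $p$ to exclude unirationality. Here the web lives on a surface that is unirational, and the obstruction comes from its monodromy. Our estimates count zeros and poles of differentials, as in the proof of the $abc$ theorem for function fields \cite{Mas84}.

\section{\bf Webs and moving curves}\label{sec2}

This section has two goals. In Proposition \ref{mono} we see that a pencil whose curves are tangent to a web singles out one direction of the web, and that this forces a field extension. In Theorem \ref{tangent} we see that a moving curve $E$ on the surface \eqref{eqY} is tangent to a certain web with $q+1$ directions, unless
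$$\gon(E)>\frac{a}{4(q+1)}.$$

For a function field $E$ in one variable over an algebraically closed field $\kappa$, we write $g(E)$ for the genus. The degree of $f\in E\setminus\kappa$ is $\deg f=[E:\kappa(f)]$, and the {\em gonality} $\gon(E)$ is the least such degree. Points and divisors of $E$ are those of its smooth projective model.

\begin{definition}
Let $L$ be the function field of a surface.
\begin{itemize}
\item[(1)] A {\em direction} on $L$ is a one-dimensional $L$-subspace of $\Omega_{L/k}$. A {\em web} is a finite set of directions.
\item[(2)] A {\em moving curve} on $L$ is a function field $E$ in one variable over an algebraically closed field $\kappa\supset k$, together with a $k$-embedding $L\subset E$ such that $E=\kappa L$.
\item[(3)] The curve $E$ is {\em tangent} to a direction $\omega$ if $\omega$ maps to zero in $\Omega_{E/\kappa}$. It is tangent to a web if it is tangent to one of its directions.
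\end{itemize}
\end{definition}

\begin{definition}\label{defpencil}
Let $K$ be the function field of a surface and $M$ a finitely generated extension of $K$. A {\em pencil} on $M/K$ is a field $M_0$ with $k\subset M_0\subset M$ such that $M$ has transcendence degree one over $M_0$ and some element of $K$ is transcendental over $M_0$. We fix an algebraic closure $\bar M$ and let $\kappa\subset\bar M$ be the algebraic closure of $M_0$. The {\em gonality} of the pencil is $\gon(\kappa M)$.
\end{definition}

\begin{remark}\label{rmpencil}
(a) Let $T$ be a surface with $k(T)\supset K$. A dominant rational map from $T$ to a curve defines a pencil on $k(T)/K$. It has gonality one exactly when the components of its geometric generic fibre are rational curves. These may be singular or multiple.

(b) If $M=k(t_1,\ldots,t_n)$ is purely transcendental, then $M/K$ has a pencil of gonality one. Indeed, the subfields obtained by omitting one variable are algebraically closed in $M$ and intersect in $k$, so one of them does not contain $K$.
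\end{remark}

We shall use the following standard facts about a function field $E/\kappa$ in one variable.

\begin{remark}\label{facts}
(a) For every $f\in E$ and every point $P$ one has $\ord_P df\geq\ord_Pf-1$, and $df$ is regular where $f$ is. The divisor of a nonzero differential has degree $2g(E)-2$.

(b) If $E=\kappa(t,f)$ with $t,f\notin\kappa$, then
$$g(E)\leq(\deg t-1)(\deg f-1).$$
This is Riemann's inequality \cite[Corollary 3.11.4]{Sti09}.

(c) A function of degree $\gon(E)$ is not a $p$-th power, so it is a separating element.

(d) If $\kappa\subsetneq E'\subset E$, then
$$\gon(E')\leq\gon(E)\leq[E:E']\gon(E').$$
The second inequality is clear. For the first, take $t\in E\setminus\kappa$. For general $\lambda\in\kappa$, no zero of $t-\lambda$ lies over the same point of $E'$ as a pole of $t$. The norm of $t-\lambda$ is then a function of degree $\deg t$ on $E'$.
\end{remark}

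The next proposition is the obstruction.

\begin{proposition}\label{mono}
Let $L/K$ be a finite Galois extension of function fields of surfaces, with group $G$. Let $M_0$ be a pencil on $M/K$, and fix a $K$-embedding $L\subset\bar M$. Then $\kappa L$ is a moving curve on $L$. If it is tangent to a direction $\omega$ with stabilizer $G_\omega\subset G$, then
$$L^{G_\omega}\subset M.$$
\end{proposition}

\begin{proof}
The field $E=\kappa L$ is finitely generated over $\kappa$, lies in $\bar M$, and differs from $\kappa$. Hence it is a moving curve. The image of $\Omega_{L/k}$ spans the nonzero space $\Omega_{E/\kappa}$ over $E$. Since $\Omega_{L/k}$ has dimension two, the kernel of $\Omega_{L/k}\to\Omega_{E/\kappa}$ is exactly $\omega$.

Let $\sigma$ be an automorphism of $\bar M$ over $M$. It preserves $\kappa$ and $L$, hence also $E$ and the above kernel. So $\sigma|_L\in G_\omega$. The elements of $L^{G_\omega}$ are therefore fixed by every such $\sigma$. They are separable over $M$, so they belong to $M$.
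\end{proof}

Simple connectedness will come from a familiar fixed point argument. Its case $G=1$ is the middle arrow of \eqref{chain}.

\begin{lemma}\label{simply}
Let $V$ be a smooth, purely inseparably unirational surface, not necessarily complete. Let $G$ be a finite group of automorphisms of $V$, generated by elements each of which fixes some curve pointwise. Then every smooth projective model $X$ of $k(V)^G$ is simply connected.
\end{lemma}

\begin{proof}
Let $X'\to X$ be a connected finite \'etale Galois cover. Choose a purely inseparable parametrization of $V$. The induced map $\PP^2\dashrightarrow X$ is defined on the complement of a finite set. This complement is simply connected by purity of the branch locus \cite[X.3.3, XI.1.1]{SGA1}, so the map lifts to $X'$. We obtain an embedding $k(X')\subset k(\PP^2)$ over $k(X)$. As $k(X')/k(X)$ is separable, its image lies in $k(V)$.

Thus $G$ surjects onto the group of deck transformations of $X'$, and there is an equivariant rational map $V\dashrightarrow X'$. It is defined outside a finite set, so each of the given generators has a fixed point on $X'$. A deck transformation with a fixed point is the identity. Hence $X'=X$.
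\end{proof}

We turn to the scheme $Y$ defined by \eqref{eqY}. Here $q>1$ is a power of $p$, $a\geq q$ is a power of $q$, and $b=aq$.

\begin{lemma}\label{lemY}
$Y$ is a smooth irreducible surface. For large $N$ the field $k(Y)(y^{1/p^N})$ is purely transcendental over $k$.
\end{lemma}

\begin{proof}
The projection of $Y$ to the $(x,y)$-plane is an \'etale torsor under $\FF_a\times\FF_b$, acting by translation on $(w,z)$. So $Y$ is smooth, and each of its components dominates the plane. Let $k_0$ be the perfect closure of $k(y)$, and let $H$ be the generic fibre of $y\colon Y\to\mathbb A^1$, with scalars extended to $k_0$. The equations \eqref{eqY} are additive in $(x,w,z)$. Hence $H$ is a smooth one-dimensional subgroup of $\mathbb G_a^3$.

{\bf Step 1:} $H$ is geometrically connected. In the coordinates $w_1=w-y^{1/a}x$ and $z_1=z-y^{1/b}x$, its equations are
$$w_1^a-w_1=Ax,\qquad z_1^b-z_1=A'x,$$
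where $A=y^{1/a}-y^a$ and $A'=y^{1/b}-y^b$ are linearly independent over $k$. Let $H_0$ be a component of $H$ over $\bar k_0$, and suppose that its stabilizer in $\FF_a\times\FF_b$ is a proper subgroup. The stabilizer is then annihilated by a form
$$(s,t)\mapsto\Tr_{\FF_a/\FF_p}(\lambda s)+\Tr_{\FF_b/\FF_p}(\mu t),\qquad(0,0)\neq(\lambda,\mu)\in\FF_a\times\FF_b.$$
It therefore leaves invariant the function
$$\theta=\sum_{1\leq p^i<a}(\lambda w_1)^{p^i}+\sum_{1\leq p^i<b}(\mu z_1)^{p^i}$$
on $H_0$, so that $\theta\in\bar k_0(x)$. But $\theta^p-\theta=(\lambda A+\mu A')x$ has a simple pole at $x=\infty$, which is impossible.

{\bf Step 2:} It follows that $Y$ is irreducible. Moreover $H$ is a smooth connected unipotent group of dimension one over a perfect field, so $H\cong\mathbb G_a$ by \cite[Corollary 15.5]{Bor91}. Thus $k(Y)k_0=k_0(\tau)$ for some $\tau$. For large $N$ we have $\tau\in k(Y)(y^{1/p^N})$ and $x,w,z\in k(y^{1/p^N},\tau)$, and then these two fields coincide.
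\end{proof}

Consider the $q+1$ linear forms and their product,
$$\Lambda=\{y\}\cup\{x-\alpha y:\alpha\in\FF_q\},\qquad \delta=\prod_{\ell\in\Lambda}\ell=x^qy-xy^q.$$
Let $W$ be the web on $k(Y)$ whose directions are spanned by the differentials $d\ell$, $\ell\in\Lambda$. The following estimate expresses the fact that the product of these differentials vanishes to high order at infinity.

\begin{lemma}\label{estimate}
Let $E$ be a moving curve on $k(Y)$ which is not tangent to $W$. For a point $P$ of $E$ put $n_P=\max\{0,-\ord_Px,-\ord_Py\}$, and let $h=\sum_Pn_P$. Then
\begin{itemize}
\item[(i)] $\ord_Pw\geq-2n_P$ and $\ord_Pz\geq-2n_P$ for all $P$;
\item[(ii)] $(a-2q-3)\,h\leq(q+1)\big(2g(E)-2\big)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) If $\ord_Pw<0$, then \eqref{eqY} gives $a\ord_Pw\geq-(a+1)n_P$. The same argument applies to $z$.

(ii) Differentiating \eqref{eqY} we get
$$dw=y^a\,dx-x^a\,dy,\qquad dz=y^b\,dx-x^b\,dy.$$
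Since $x^by^a-x^ay^b=\delta^a$, these equations give
$$\delta^a\,dx=x^b\,dw-x^a\,dz,\qquad\delta^a\,dy=y^b\,dw-y^a\,dz.$$
The forms $\ell\in\Lambda$ have coefficients in $\FF_q$, so for each of them
\begin{equation}\label{identity}
d\ell=\frac{\ell^b}{\delta^a}\,dw-\frac{\ell^a}{\delta^a}\,dz.
\end{equation}

Fix a point $P$ with $n=n_P>0$. Choose $\ell_P\in\Lambda$ whose order $m$ at $P$ is largest, so that $m\geq-n$. Any two members of $\Lambda$ span $x$ and $y$. Hence the other $q$ members have order exactly $-n$, and $\ord_P\delta=m-qn$. Therefore
\begin{eqnarray*}
\ord_P(\ell_P^b/\delta^a)&=&a\big((q-1)m+qn\big)\ \geq\ an,\\
\ord_P(\ell_P^a/\delta^a)&=&aqn\ \geq\ an.
\end{eqnarray*}
By (i) and Remark \ref{facts}(a), the orders of $dw$ and $dz$ at $P$ are at least $-2n-1\geq-3n$. So \eqref{identity} yields
$$\ord_Pd\ell_P\geq(a-3)n.$$
Each of the other $q$ differentials has order at least $-n-1\geq-2n$. Altogether,
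$$\sum_{\ell\in\Lambda}\ord_Pd\ell\geq(a-2q-3)\,n_P.$$
This also holds when $n_P=0$, because then every $\ell$ is regular at $P$. By hypothesis all $d\ell$ are nonzero in $\Omega_{E/\kappa}$. Summing over $P$ gives (ii).
\end{proof}

\begin{theorem}\label{tangent}
Every moving curve $E$ on $k(Y)$ with $4(q+1)\gon(E)\leq a$ is tangent to $W$.
\end{theorem}

\begin{proof}
Suppose that $E$ is not tangent to $W$. Put $c=\gon(E)$, and let $h$ be as in Lemma \ref{estimate}. We have $h>0$, since $dx\neq0$. We claim that
\begin{equation}\label{genus}
g(E)\leq2(c-1)h.
\end{equation}
This is clear if $c=1$. Otherwise let $t$ be a function of degree $c$. By Remark \ref{facts}(c) the extension $E/\kappa(t)$ is separable, so it has finitely many intermediate fields. Since $E=\kappa(x,y,w,z)$ and $\kappa$ is infinite, some $\kappa$-linear combination $f$ of $x,y,w,z$ generates it. Lemma \ref{estimate}(i) gives $\deg f\leq2h$, and \eqref{genus} follows from Remark \ref{facts}(b).

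Now Lemma \ref{estimate}(ii) gives $a-2q-3<4(q+1)(c-1)$. Hence $a<4(q+1)c$, contrary to the assumption.
\end{proof}

\section{\bf Separable degrees and cyclic planes}\label{sec3}

We now pass to the quotient of $Y$ and obtain the main result (Theorem \ref{main}, Corollary \ref{cormain}). Afterwards we apply the same obstruction to the cyclic planes of Hoang and Shimada (Theorem \ref{thmBH}, Corollary \ref{corBH}).

Let $G=\mathrm{SL}_2(\FF_q)$ act linearly on $x,y$ and trivially on $w,z$. The right-hand sides of \eqref{eqY} are invariant, because they are the determinants formed by $(x^a,y^a)$, respectively $(x^b,y^b)$, and $(x,y)$. So $G$ acts faithfully on $Y$. Let $B\subset G$ be the stabilizer of the line $\FF_q\,y$, and put
$$L=k(Y),\qquad K_1=L^B,\qquad K=L^G.$$
The extension $K_1/K$ is separable of degree $q+1$. Its Galois closure has group $\mathrm{PSL}_2(\FF_q)$.

\begin{theorem}\label{main}
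Let $\gamma\geq1$ be an integer, and assume that
$$a\geq4\gamma(q+1)(q^3-q).$$
Let $X$ be a smooth projective surface with function field $K$. Then
\begin{itemize}
\item[(i)] $X$ is simply connected;
\item[(ii)] $X$ has a parametrization of separable degree $q+1$;
\item[(iii)] if an extension $M/K$ has a pencil of gonality at most $\gamma$, then $K_1$ embeds in $M$ over $K$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) The group $G$ is generated by transvections. A transvection fixes a line of the $(x,y)$-plane pointwise. As it fixes $w$ and $z$, it also fixes pointwise the preimage of this line in $Y$. The assertion follows from Lemmas \ref{simply} and \ref{lemY}.

(ii) Take $N$ such that $R=L(y^{1/p^N})$ is purely transcendental over $k$. The elements of $B$ multiply $y$ by constants, so the action of $B$ extends to $R$. The extension $R/R^B$ is separable, and hence $R^B$ is purely transcendental over $k$ by \cite{Zar58}. The $p^N$-th power of any element of $R^B$ lies in $L^B$. Thus $R^B/K_1$ is purely inseparable, and $R^B/K$ has separable degree $q+1$.

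(iii) Let $\kappa\subset\bar M$ be attached to the pencil as in Definition \ref{defpencil}, and fix a $K$-embedding $L\subset\bar M$. The degree of $\kappa ML$ over $\kappa M$ is at most $|G|=q^3-q$. By Remark \ref{facts}(d),
$$\gon(\kappa L)\leq\gon(\kappa ML)\leq(q^3-q)\gamma.$$
By Theorem \ref{tangent}, the moving curve $\kappa L$ is tangent to $\omega=L\,d\ell$ for some $\ell\in\Lambda$. Since $dx,dy$ form a basis of $\Omega_{L/k}$, the group $G_\omega$ is the stabilizer of the line $\FF_q\,\ell$. It is conjugate to $B$, so $L^{G_\omega}$ is isomorphic to $K_1$ over $K$. Proposition \ref{mono} gives $L^{G_\omega}\subset M$.
\end{proof}

\begin{corollary}\label{cormain}
The simply connected unirational surface $X$ has no pencil of gonality at most $\gamma$, and in particular no pencil of rational curves. For every $n\geq0$, each parametrization of $X\times\PP^n$ has separable degree divisible by $q+1$, and
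$$\sd(X\times\PP^n)=q+1.$$
Hence none of the varieties $X\times\PP^n$ is purely inseparably unirational.
\end{corollary}

\begin{proof}
The first assertion is Theorem \ref{main}(iii) for $M=K$. Next, let $M$ be a finite extension of $K(s_1,\ldots,s_n)$ which is purely transcendental over $k$. By Remark \ref{rmpencil}(b) and Theorem \ref{main}(iii), it contains a copy of $K_1$ over $K$. So it contains the separable extension $K_1(s_1,\ldots,s_n)$ of degree $q+1$. The value $q+1$ is attained by Theorem \ref{main}(ii).
\end{proof}

The proof also shows that the monodromy group of the separable part of any such parametrization surjects onto $\mathrm{PSL}_2(\FF_q)$. For $q\geq4$ it is therefore never solvable.

We come to the cyclic planes. Let $r$ be a divisor of $q+1$, and let $Z$ be the smooth irreducible affine surface
$$w^r=(x-y^q)(y-x^q),\qquad w\neq0.$$
Let $\iota$ be the involution which interchanges $x$ and $y$ and fixes $w$, and let $S$ be a smooth projective model of $Z/\langle\iota\rangle$. The right-hand side is a polynomial $F(u,v)$ of degree $q+1$ in $u=x+y$ and $v=xy$. So $S$ is birational to the cyclic plane $w^r=F(u,v)$. The branch curve $F=0$ is the Ballico--Hefez curve
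$$t\mapsto(t+t^q,\ t^{q+1}).$$
Its tangent lines are the images of the lines $x=\mathrm{const}$. Two of them pass through a general point of the plane, and they form the web that we shall use. The role of Lemma \ref{estimate} is played by the following count.

\begin{lemma}\label{graph}
Let $E/\kappa$ be a function field in one variable, let $f_1,f_2\in E\setminus\kappa$ with $df_1\neq0$, and let $Q>1$ be a power of $p$. Then
$$U=\dv(f_1-f_2^Q)+f_1^*\infty+Q\,f_2^*\infty$$
is an effective divisor of degree $\deg f_1+Q\deg f_2$, and
$$\#\Supp U\geq Q\deg f_2-\deg f_1-\big(2g(E)-2\big).$$
\end{lemma}

\begin{proof}
We have $f_1\neq f_2^Q$, since $df_1\neq0$. The divisor $U$ is the pull-back of the diagonal of $\PP^1\times\PP^1$ under $(f_1,f_2^Q)$, which gives the first assertion. Let $P$ have multiplicity $m>0$ in $U$. Replacing both functions by their inverses if necessary, we may assume that they are regular at $P$. Then $m=\ord_P(f_1-f_2^Q)$, and $df_1=d(f_1-f_2^Q)$ has order at least $m-1$. So the ramification divisor of $f_1$ is at least $U-U_{\mathrm{red}}$. By the Hurwitz formula,
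$$2g(E)-2+2\deg f_1\geq\deg U-\#\Supp U.\qedhere$$
\end{proof}

\begin{theorem}\label{thmBH}
Assume that $r(q-3)\geq2(q+1)$. Then $S$ is simply connected and unirational, and it has no pencil of rational curves. Every parametrization of $S$ factors through the double cover $Z\dashrightarrow S$, and $\sd(S)=2$.
\end{theorem}

The assumption holds for $r=q+1$ when $q\geq5$, and for every $r\geq3$ when $q\geq11$.

\begin{proof}
{\bf Step 1:} The unirationality is due to \cite{HS15}; we need it in explicit form. Put $\xi=x^{1/q}$ and $\tau=w\,(\xi-y)^{-(q+1)/r}$. Then
$$\tau^r=\frac{y-\xi^{q^2}}{\xi-y},$$
so $k(Z)(\xi)=k(\xi,\tau)$. Since $dx\neq0$ on $Z$, this is a purely inseparable parametrization of $Z$ of degree $q$. In particular $\sd(S)\leq2$. The involution $\iota$ fixes the curve $x=y$ pointwise, so $S$ is simply connected by Lemma \ref{simply}.

{\bf Step 2:} Let $M/k(S)$ have a pencil of gonality one. We show that $M$ contains a copy of $k(Z)$ over $k(S)$. By Remark \ref{rmpencil} this gives the remaining assertions. Embed $k(Z)$ in $\bar M$ over $k(S)$, and put $E=\kappa\,k(Z)$. The involution interchanges the directions spanned by $dx$ and $dy$. By Proposition \ref{mono} it is enough to show that $dx$ or $dy$ vanishes in $\Omega_{E/\kappa}$.

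Suppose that neither does, and put $h=\deg x+\deg y$. The field $E_0=\kappa\,k(S)$ lies in $\kappa M$, so it is rational by L\"uroth's theorem. We have $E=E_0(x)=E_0(y)$ and $[E:E_0]\leq2$. By Remark \ref{facts}(b), $g(E)$ is smaller than both $\deg x$ and $\deg y$. Hence $2g(E)-2<h$.

Let $U$ and $V$ be the divisors of Lemma \ref{graph} for the pairs $(x,y)$ and $(y,x)$, with $Q=q$. Then
$$\#\Supp U+\#\Supp V\geq(q-1)h-2\big(2g(E)-2\big)>(q-3)h.$$
On the other hand, the effective divisor
$$U+V=r\dv(w)+(q+1)(x^*\infty+y^*\infty)$$
is divisible by $r$ and has degree $(q+1)h$. So each of the two supports has at most $(q+1)h/r$ points. This gives $2(q+1)>r(q-3)$, a contradiction.
\end{proof}

For $r=q+1$, when $S$ is birational to a surface of degree $q+1$ in $\PP^3$, the same count also controls the inseparable degree.

\begin{corollary}\label{corBH}
Let $q\geq5$ and $r=q+1$. The degree of every parametrization of $Z$ is divisible by $q$, and that of every parametrization of $S$ is divisible by $2q$. Both values are attained.
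\end{corollary}

\begin{proof}
The values are attained by Step 1 above. Let $M=k(t_1,t_2)$ be a finite extension of $k(Z)$. By Theorem \ref{thmBH} it suffices to show that $x$ or $y$ is a $q$-th power in $M$.

If $x$ and $y$ are both $p$-th powers, then so is $w$, as $p\nmid q+1$, and the three $p$-th roots satisfy the same equation. Extracting roots as often as possible and using the symmetry, we may assume that $y\notin M^p$. Write $x=\xi^D$, where $\xi\notin M^p$ and $D\geq1$ is a power of $p$. Suppose that $D<q$, and put $Q=q/D$. Then
$$w^{q+1}=(\xi-y^Q)^D\,(y-\xi^{Dq}).$$
After a general linear change of $t_1,t_2$, both $\xi$ and $y$ have nonzero derivative with respect to $t_2$. View them as functions of $t_2$ over the algebraic closure of $k(t_1)$, of degrees $d_1$ and $d_2$.

Let $U$ and $V$ be the divisors of Lemma \ref{graph} attached to $\xi-y^Q$ and $y-\xi^{Dq}$. Then
$$DU+V=(q+1)\big(\dv(w)+D\,\xi^*\infty+y^*\infty\big),$$
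so each of them is supported on at most $Dd_1+d_2$ points. Lemma \ref{graph} in genus zero gives
$$Qd_2-d_1<Dd_1+d_2,\qquad Dq\,d_1-d_2<Dd_1+d_2.$$
Since $Q\geq2$, the first inequality implies $d_2<2Dd_1$. The second then gives $(q-1)Dd_1<2d_2<4Dd_1$, which contradicts $q\geq5$. Hence $D\geq q$.
\end{proof}

In particular, if moreover $q>p$, then $Z$ is purely inseparably unirational but is not a Zariski surface.

\end{document}
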